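\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\theoremstyle{remark}
\newtheorem{Example}{Example}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Sone}{\mathbb S^1}
\newcommand{\Nil}{{\rm Nil}_3}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\LR}{\Lambda^{\R}}
\newcommand{\di}{\operatorname{diag}}
\newcommand{\arr}[4]{\begin{bmatrix}#1&#2\\ #3&#4\end{bmatrix}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[A loop group method for CMC surfaces]{A loop group method for all
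constant mean curvature surfaces in the Heisenberg group and in $E(\kappa,\tau)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a family of flat connections, a Sym formula and a generalized
Weierstrass type representation for surfaces of any constant mean curvature
$H$ in any of the spaces $E(\kappa,\tau)$, with vertical points allowed. The
Iwasawa decomposition of the loop group involved is global when
$4H^2+\kappa>0$. As an application, for $\kappa\le0$ the space
$E(\kappa,\tau)$ contains an immersed torus of constant mean curvature $H$ if
and only if $4H^2+\kappa>0$. In particular, the Heisenberg group contains such
a torus for every $H\neq0$.
\end{abstract}
\maketitle

\section*{Introduction}
Constant mean curvature (CMC) surfaces in space forms can be produced from
holomorphic data by factorizing loops \cite{DPW}. Abresch and Rosenberg
\cite{AR} showed that CMC surfaces in the homogeneous spaces $E(\kappa,\tau)$
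also carry a holomorphic quadratic differential. It is therefore natural to
look for a loop group method in these spaces, which include
$\mathbb H^2\times\R$, $\mathbb S^2\times\R$, the Berger spheres,
$\widetilde{{\rm SL}_2\R}$ and the Heisenberg group $\Nil=E(0,1/2)$.

Dorfmeister, Inoguchi and Kobayashi \cite{DIK} found such a method for
\emph{minimal, nowhere vertical} surfaces in $\Nil$; see also Cartier
\cite{Cartier}. For $H\ne0$ they obtained a family of flat connections, but
they showed that the corresponding family of surfaces does not stay in $\Nil$,
and their representation does not cover this case. The further developments
\cite{DIK2,Kob} concern the same class of minimal surfaces. Harmonic map
methods also apply to $H=1/2$ in $\mathbb H^2\times\R$ \cite{FM1} and to minimal
surfaces in products \cite{HKS}, and Lax pairs for the sigma model on a Berger
sphere are known in physics \cite{Cher,KY}. We know of no generalized
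Weierstrass type representation for nonminimal CMC surfaces in $\Nil$.

Our approach is to let the ambient space depend on the spectral parameter.
Daniel \cite{Daniel} attached to a CMC surface in $E(\kappa,\tau)$ a circle of
isometric \emph{sister surfaces}, lying in spaces
$E(\kappa(\lambda),\tau(\lambda))$, $\lambda\in\Sone$. We frame their
projections to the base surfaces. The result is a loop whose value at $\lambda$
is an isometry of the plane of curvature $\kappa(\lambda)$. For a nonminimal
surface in $\Nil$ this curvature changes sign, so the loop has values in
${\rm SU}_2$ on some arcs and in ${\rm SU}_{1,1}$ on others.

Such loops form a real form of a complex Banach Lie group, and the whole method
can be carried out in it for all $(\kappa,\tau,H)$. Constancy of the mean
curvature is equivalent to flatness of a family of connections
(Theorem~\ref{thm:flat}). The immersion is recovered by a \emph{Sym formula}
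(Theorem~\ref{thm:Sym}). The \emph{Iwasawa decomposition} is global if
$4H^2+\kappa>0$, in spite of the noncompact arcs, and this range is sharp apart
from $\kappa=\tau=H=0$ (Theorem~\ref{thm:Iwasawa}). Our main result is the
\emph{generalized Weierstrass type representation} (Theorem~\ref{thm:DPW}).
Every holomorphic potential yields a CMC immersion without branch points, and
every CMC immersion of an open Riemann surface comes from a potential on that
surface. Vertical points need no special treatment, and the surface is complete
towards the set where the decomposition fails.

Fern\'andez and Mira \cite[Section 4.5]{FM2} asked for compact CMC surfaces of
positive genus, for instance tori, in $E(\kappa,\tau)$ with $\kappa\le0$. In
these spaces there are no rotational CMC tori. We settle the case of genus one:
tori exist exactly when $4H^2+\kappa>0$ (Theorem~\ref{thm:tori}). This extends
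Wente's theorem \cite{Wente} for $\R^3$. We do not treat closed surfaces of
higher genus.

The paper is arranged in the following way. Section~\ref{sc:surface} sets up
surface theory in terms of spinors. The flat connections and the Sym formula are
derived in Sections~\ref{sc:flat} and~\ref{sc:Sym}. Sections~\ref{sc:Iwasawa}
and~\ref{sc:DPW} contain the Iwasawa decomposition and the representation. The
tori are constructed in Section~\ref{sc:tori}.

\section{Surface theory in $E(\kappa,\tau)$}\label{sc:surface}
\subsection{}
For $\kappa,\tau\in\R$ let $E(\kappa,\tau)$ be the complete simply connected
homogeneous space that fibers over the plane of curvature $\kappa$ with bundle
curvature $\tau$. Let $E_3$ be its vertical unit Killing field, and let
$\mathcal P$ be the circle bundle of positive orthonormal frames
$(E_1,E_2,E_3)$. On $\mathcal P$ we have the dual forms
$\theta=\theta_1+i\theta_2$ and $\theta_3$, and the connection form $\omega$ of
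the base. In the usual coordinates $w=x_1+ix_2$ and $x_3$, with $\chi$ the angle
of the frame,
\begin{equation}\label{eq:coord}
\begin{gathered}
\theta=\frac{e^{-i\chi}dw}{1+\frac\kappa4|w|^2},\qquad
\theta_3=dx_3+\tau\sigma,\qquad \omega=d\chi+\frac\kappa2\sigma,\\
\text{where}\quad\sigma=\frac i2\,\frac{\bar w\,dw-w\,d\bar w}{1+\frac\kappa4|w|^2}.
\end{gathered}
\end{equation}
These coordinates are global if $\kappa\le0$. If $\kappa>0$, they describe the
universal cover of the complement of one fiber. With
$\Omega=\frac i2\theta\wedge\bar\theta$ we have
\begin{equation}\label{eq:str}
d\theta=-i\omega\wedge\theta,\qquad d\theta_3=-2\tau\Omega,\qquad
d\omega=-\kappa\Omega.
\end{equation}
A group of isometries acts simply transitively on $\mathcal P$, and
\eqref{eq:str} are its Maurer--Cartan equations. Hence forms satisfying
\eqref{eq:str} on a simply connected surface are induced by a map into
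$\mathcal P$, which is unique up to an isometry. The Levi-Civita connection is
given by
\begin{equation}\label{eq:LC}
\langle\nabla E_1,E_2\rangle=\omega-\tau\theta_3,\quad
\langle\nabla E_1,E_3\rangle=-\tau\theta_2,\quad
\langle\nabla E_2,E_3\rangle=\tau\theta_1.
\end{equation}

\subsection{}
Let $\D$ be a simply connected domain and $f:\D\to E(\kappa,\tau)$ a conformal
immersion, together with a lift to $\mathcal P$. As in \cite{BT,DIK}, there is a
nowhere zero \emph{spinor} $\psi=(\psi_1,\overline{\psi_2})^t$, unique up to
sign, such that
\begin{equation}\label{eq:spinor}
\theta=-2\psi_1^2dz+2\psi_2^2d\bar z,\qquad
\theta_3=\phi_3dz+\overline{\phi_3}d\bar z,\qquad
\phi_3=2\psi_1\overline{\psi_2}.
\end{equation}
The induced metric is $4|\psi|^4|dz|^2$, and
$\Omega=2i(|\psi_1|^4-|\psi_2|^4)\,dz\wedge d\bar z$. The unit normal $N$ has
components
\[
N_1+iN_2=2\psi_1\psi_2/|\psi|^2,\qquad N_3=(|\psi_1|^2-|\psi_2|^2)/|\psi|^2 .
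\]
Fix a real constant $H$ and put $\mu=H+i\tau$. Define a real $1$-form
$A=A'dz+A''d\bar z$ by
\begin{equation}\label{eq:A}
\omega=A-i(\mu\phi_3dz-\bar\mu\overline{\phi_3}d\bar z),
\end{equation}
and set
\begin{align*}
R_1&=(\partial_{\bar z}+\tfrac i2A'')\psi_1+\mu|\psi_2|^2\psi_2,\\
R_2&=(\partial_{\bar z}-\tfrac i2A'')\overline{\psi_2}-\mu|\psi_1|^2\overline{\psi_1},
\qquad R_3=\overline{\psi_2}R_1+\psi_1R_2 .
\end{align*}
Then
\begin{equation}\label{eq:phi3}
\partial_{\bar z}\phi_3=2\mu(|\psi_1|^4-|\psi_2|^4)+2R_3 .
\end{equation}
The following is a form of the nonlinear Dirac equation of \cite{BT}.

\begin{Proposition}\label{prop:Dirac}
The immersion $f$ has mean curvature $H$ if and only if $R_1=R_2=0$.
\end{Proposition}
\begin{proof}
Put $p=-2\psi_1^2$, $q=2\overline{\psi_2}^{\,2}$ and
$\omega''=\omega(\partial_{\bar z})$. By \eqref{eq:LC} the components of
$T=\nabla_{\partial_{\bar z}}f_z$ are
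\begin{align*}
T_1+iT_2&=p_{\bar z}+i(\omega''-\tau\overline{\phi_3})p-i\tau\phi_3\bar q,\\
T_1-iT_2&=q_{\bar z}-i(\omega''-\tau\overline{\phi_3})q+i\tau\phi_3\bar p,\\
T_3&=\partial_{\bar z}\phi_3-2i\tau(|\psi_1|^4-|\psi_2|^4).
\end{align*}
The mean curvature equals $H$ exactly when $T-2|\psi|^4HN=0$. The corresponding
components of this vector are $-4\psi_1R_1$, $4\overline{\psi_2}R_2$ and $2R_3$.
Since $\psi\neq0$, they all vanish if and only if $R_1=R_2=0$.
\end{proof}

\section{Constant mean curvature surfaces and flat connections}\label{sc:flat}
\subsection{}
Put $\Delta=H^2+\kappa/4$ and
\begin{gather*}
H(\lambda)=\frac{\lambda^{-1}\mu+\lambda\bar\mu}{2},\qquad
\tau(\lambda)=\frac{\lambda^{-1}\mu-\lambda\bar\mu}{2i},\\
\delta(\lambda)=\Delta-H(\lambda)^2
=\delta_0-\tfrac14(\lambda^{-2}\mu^2+\lambda^2\bar\mu^2),\qquad
\delta_0=\Delta-\tfrac12|\mu|^2 .
\end{gather*}
The letters $H$ and $\tau$ without an argument always denote the original
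constants. Note that $\delta(1)=\kappa/4$ and $\max_{\Sone}\delta=\Delta$.

We multiply arrays of functions of $\lambda$ by the rule
\begin{equation}\label{eq:product}
\arr abcd\arr{a'}{b'}{c'}{d'}
=\arr{aa'-\delta bc'}{ab'+bd'}{ca'+dc'}{dd'-\delta cb'} .
\end{equation}
Where $\delta\ne0$, this is the product of the ordinary matrices
$\left(\begin{smallmatrix}a&-\delta b\\ c&d\end{smallmatrix}\right)$. The entries
of an array $X$ are also written $X_{jk}$. The determinant
$\det X=ad+\delta bc$ is multiplicative, and
$X^{-1}=(\det X)^{-1}\left[\begin{smallmatrix}d&-b\\-c&a\end{smallmatrix}\right]$.
For a function $g$ put $g^*(\lambda)=\overline{g(1/\bar\lambda)}$. Then
\[
X^*=\arr{d^*}{c^*}{b^*}{a^*}
\]
defines an antilinear \emph{automorphism}: $(XY)^*=X^*Y^*$. Functions and arrays
fixed by $*$ are called \emph{real}.

Let $\cW$ be the Wiener algebra of absolutely convergent Fourier series on
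$\Sone$. Let $\cA$ be the Banach algebra of arrays over $\cW$ with $a,d$ even
and $b,c$ odd in $\lambda$. Let $\cA^+$ consist of the arrays whose entries
contain no negative powers of $\lambda$. It is a subalgebra, because
$\lambda^2\delta$ is a polynomial. Put $\cA^-=(\cA^+)^*$. Then $\cA^+\cap\cA^-$
consists of the constant diagonal arrays. We shall use the Banach Lie groups
\[
\Lambda=\{X\in\cA\mid\det X=1\},\quad \Lambda^+=\Lambda\cap\cA^+,\quad
\LR=\{X\in\Lambda\mid X^*=X\}.
\]
The intersection $\LR\cap\Lambda^+$ is ${\rm U}_1=\{\di(e^{it},e^{-it})\}$.

\subsection{}
Given a nowhere zero $\psi$ and a real $1$-form $A$, define
\begin{gather*}
\theta^\lambda=-2\lambda^{-1}\psi_1^2dz+2\lambda\psi_2^2d\bar z,\qquad
\theta_3^\lambda=\lambda^{-1}\phi_3dz+\lambda\overline{\phi_3}d\bar z,\\
\omega^\lambda=A-i(\lambda^{-2}\mu\phi_3dz-\lambda^2\bar\mu\overline{\phi_3}d\bar z).
\end{gather*}
For $s=(s_1,s_2)^t\in\C^2$ put
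\[
\cN(s)=\arr{-\lambda^{-2}\mu s_1s_2}{2\lambda^{-1}s_2^2}
{-2\lambda^{-1}s_1^2}{\lambda^{-2}\mu s_1s_2}.
\]
With $\sigma_3=\di(1,-1)$, our family of connection forms is
\begin{equation}\label{eq:alpha}
\alpha^\lambda=\arr{-\frac i2\omega^\lambda}{(\theta^\lambda)^*}
{\theta^\lambda}{\frac i2\omega^\lambda}
=\cN(\psi)\,dz+\cN(\psi)^*d\bar z-\tfrac i2A\sigma_3 .
\end{equation}
It takes values in the Lie algebra of $\LR$.

\begin{Theorem}\label{thm:flat}
A conformal immersion $f:\D\to E(\kappa,\tau)$ has constant mean curvature $H$
if and only if $d+\alpha^\lambda$ is flat for all $\lambda\in\Sone$. Conversely,
every pair $(\psi,A)$, with $\psi$ nowhere zero, for which $d+\alpha^\lambda$ is
flat belongs to such an immersion. This immersion is unique up to an isometry.
\end{Theorem}
\begin{proof}
The entries of $d\alpha^\lambda+\alpha^\lambda\wedge\alpha^\lambda$ are, up to
conjugation and constant factors, the left-hand sides of the identities
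\begin{align}
d\theta^\lambda+i\omega^\lambda\wedge\theta^\lambda
&=4(\lambda^{-1}\psi_1R_1+\lambda\psi_2\overline{R_2})\,dz\wedge d\bar z,
\label{eq:curv1}\\
d\omega^\lambda+4\delta\,\Omega
&=dA+4\delta_0\Omega
+2i(\lambda^{-2}\mu R_3+\lambda^2\bar\mu\overline{R_3})\,dz\wedge d\bar z.
\label{eq:curv2}
\end{align}
These hold for any pair $(\psi,A)$; the second one follows from \eqref{eq:phi3}.
If $f$ has mean curvature $H$, then all $R_j$ vanish. Thus \eqref{eq:curv1} is
zero, and \eqref{eq:curv2} is independent of $\lambda$. At $\lambda=1$ it is
zero by \eqref{eq:str}.

Conversely, flatness gives $\psi_1R_1=\overline{\psi_2}R_2=\mu R_3=0$. If
$\mu\ne0$, then $R_1=R_2=0$, since $\psi\ne0$. If $\mu=0$, then $R_j$ ($j=1,2$)
vanishes where $\psi_j\ne0$ and in the interior of the zero set of $\psi_j$,
hence everywhere. Now \eqref{eq:phi3} gives $d\theta_3=-2\tau\Omega$, and the
other two equations \eqref{eq:str} are flatness at $\lambda=1$. So the forms
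\eqref{eq:spinor} and \eqref{eq:A} come from a conformal immersion, and
Proposition~\ref{prop:Dirac} applies.
\end{proof}

\begin{Definition}
A solution $F:\D\to\LR$ of $F^{-1}dF=\alpha^\lambda$ is an \emph{extended frame}
of $f$.
\end{Definition}
Changing the lift of $f$ to $\mathcal P$ multiplies $F$ on the right by a
${\rm U}_1$-valued function.

\begin{Remark}
(1) For fixed $\lambda\in\Sone$, the forms
$\theta^\lambda,\theta_3^\lambda,\omega^\lambda$ are those of Daniel's sister
surface of mean curvature $H(\lambda)$ in $E(4\delta(\lambda),\tau(\lambda))$.
Since the ambient space varies, there is no conflict with the obstruction in
\cite[Section 4.3]{DIK}.

(2) For minimal surfaces in $\Nil$ we have $\delta=-H(\lambda)^2$. Multiplying
$b$ and $c$ by $H(\lambda)$ then maps $\LR$ to ordinary ${\rm SU}_{1,1}$-valued
loops. The $\lambda^{-2}$-coefficient of the connection becomes a nilpotent
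matrix with image $\C(\overline{\psi_2},\psi_1)^t$. It can be made triangular in
${\rm SU}_{1,1}$ only if $|\psi_1|\neq|\psi_2|$, that is, away from vertical
points. We never make this normalization.
\end{Remark}

\section{Sym formula}\label{sc:Sym}
Put $\zeta=\lambda^2$, and regard even functions of $\lambda$ as functions of
$\zeta$. For $\mu\ne0$ write
\[
\zeta\delta=-\tfrac14\bar\mu^2(\zeta-\zeta_1)(\zeta-\zeta_2).
\]
For $g$ holomorphic near the nodes $1,\zeta_1,\zeta_2$, let $\mathcal S(g)$ be
the second divided difference of $g$ at these nodes, that is, the coefficient of
$\zeta^2$ in its Hermite interpolation polynomial. Thus
\begin{equation}\label{eq:S}
\mathcal S(1)=\mathcal S(\zeta)=0,\qquad
\mathcal S(\zeta\delta g)=-\tfrac14\bar\mu^2g(1).
\end{equation}

\begin{Theorem}\label{thm:Sym}
Let $\mu\ne0$, and let $F$ be an extended frame of $f$ which is holomorphic in
$\lambda$ on an annulus containing $\Sone$ and the zeros of $\delta$. On every
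simply connected domain where $F_{11}|_{\lambda=1}\ne0$, the immersion $f$ is
congruent to
\begin{equation}\label{eq:Sym}
x_1+ix_2=\frac{F_{21}}{F_{11}}\bigg|_{\lambda=1},\qquad
x_3=\Re\left\{\frac1{\bar\mu^2}\,
\mathcal S\Big((\bar\mu\zeta-\mu)\log\frac{F_{11}}{F_{22}}\Big)\right\}.
\end{equation}
Here the logarithm is any branch near the nodes that is continuous in $z$. If
$\mu=0$, the same holds for every extended frame with
$x_3=2\Re\int\phi_3\,dz$.
\end{Theorem}
The hypothesis on $F$ holds as soon as $F(z_0)=1$ at some point, because
$\alpha^\lambda$ is a Laurent polynomial. If $\kappa\le0$, then
$|F_{11}|\ge1$ at $\lambda=1$, so the formula is global. If $\kappa>0$, it
applies near any given $z_0$ to the frame $F(z_0)^{-1}F$.

\begin{proof}
We have $F_{11}F_{22}\ne0$ near the nodes, since $F_{11}F_{22}=1$ at the zeros
of $\delta$. There we put
\[
w=\frac{F_{21}}{F_{11}},\quad \tilde w=\frac{F_{12}}{F_{22}},\quad
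\chi=i\log\frac{F_{11}}{F_{22}},\quad
\sigma=\frac i2\,\frac{\tilde w\,dw-w\,d\tilde w}{1+\delta w\tilde w}.
\]
Using $F_{11}F_{22}(1+\delta w\tilde w)=1$, the equation
$F^{-1}dF=\alpha^\lambda$ gives
\begin{equation}\label{eq:Fcoord}
\theta^\lambda=\frac{e^{-i\chi}dw}{1+\delta w\tilde w},\qquad
\omega^\lambda=d\chi+2\delta\sigma .
\end{equation}
At $\lambda=1$ these are two of the three equations \eqref{eq:coord}. It remains
to prove that $dx_3=(\theta_3^\lambda-\tau\sigma)|_{\lambda=1}$, which is clear
if $\mu=0$.

In the odd Laurent polynomial
$2\delta\theta_3^\lambda-\tau(\lambda)\omega^\lambda$ the terms in
$\lambda^{\pm3}$ cancel. So its product with $\lambda$ is of degree at most one
in $\zeta$. By \eqref{eq:Fcoord},
\[
\lambda\tau(\lambda)\,d\chi\equiv
2\zeta\delta\cdot\lambda^{-1}\big(\theta_3^\lambda-\tau(\lambda)\sigma\big)
\]
modulo such polynomials. The left-hand side equals
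$\frac12(\mu-\bar\mu\zeta)\,d\log(F_{11}/F_{22})$. Applying $\mathcal S$ and
using \eqref{eq:S} gives the claim.
\end{proof}

\begin{Remark}
For $\Nil$ the nodes are $1$, $1$ and $\mu^2/\bar\mu^2$. They coalesce exactly
when $H=0$, and then $\mathcal S=\frac12\partial_\zeta^2|_{\zeta=1}$. This
accounts for the second derivative in the Sym formula of \cite{DIK}.
\end{Remark}

\section{Iwasawa decomposition}\label{sc:Iwasawa}
The polynomial $\lambda^2\delta$ has a zero $\lambda_0$ with $|\lambda_0|\le1$.
Indeed, we can take $\lambda_0=0$ if $\mu=0$, and otherwise the zeros are
symmetric in $\Sone$. On $\cA^+$ the maps $X\mapsto X_{11}(\lambda_0)$ and
$X\mapsto X_{22}(\lambda_0)$ are multiplicative, and their product is
$\det X(\lambda_0)$. Hence
\[
\Lambda^+_{>0}=\{B\in\Lambda^+\mid B_{11}(\lambda_0)>0\}
\]
is a subgroup of $\Lambda^+$ complementary to ${\rm U}_1$. Put
$\cB=\LR\cdot\Lambda^+$.

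\begin{Theorem}\label{thm:Iwasawa}
\mbox{}
\begin{enumerate}
\item The set $\cB$ is open, and multiplication
$\LR\times\Lambda^+_{>0}\to\cB$ is a real analytic diffeomorphism.
\item If $4H^2+\kappa>0$, then $\cB=\Lambda$.
\item If $4H^2+\kappa\le0$ and $(\kappa,\tau,H)\ne(0,0,0)$, then $\cB$ does not
contain the identity component of $\Lambda$.
\item There is $J_0\in\Lambda$, with $J_0=1$ unless $4H^2+\kappa<0$, such that
the complement of $\cB\cup J_0\cB$ is locally the zero set of a real analytic
function. In particular, $\cB\cup J_0\cB$ is dense in the identity component.
\end{enumerate}
\end{Theorem}
Parts (2) and (4) are counterparts of the decompositions for ${\rm SU}_2$ in
\cite{PS} and for ${\rm SU}_{1,1}$ in \cite{BRS}. We use the following theorem
of Gohberg and Krein \cite{GK}. Let $\cW^+\subset\cW$ consist of the series
without negative powers, and let $P_+$ be the projection onto it. If
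$G\in{\rm GL}_n(\cW)$, then $v\mapsto P_+(Gv)$ is a Fredholm operator on
$(\cW^+)^n$, and its index is minus the winding number of $\det G$.

\begin{proof}
(1) A traceless $X\in\cA$ is a sum of traceless $X_\pm\in\cA^\pm$, and
$X=(X_-+X_-^*)+(X_+-X_-^*)$. So the Lie algebras of $\LR$ and $\Lambda^+_{>0}$
are complementary closed subspaces. The two groups intersect trivially, and the
inverse function theorem gives (1).

(2) Let $\Phi\in\Lambda$ and $G=(\Phi^*)^{-1}\Phi$, so that $G^*=G^{-1}$.
Consider
\[
T_\Phi:\cA^+\to\cA/\cA^-,\quad X\mapsto GX,\qquad W=\ker T_\Phi .
\]
The coordinates $(a,b/\lambda,c/\lambda,d)$ identify $\cA$ with $\cW^4$ in the
variable $\zeta$, and $\cA^+$ with $(\cW^+)^4$. They identify $\cA^-$ with
$\di(\zeta,1,1,\zeta)\ker P_+$. Left multiplication by $G$ acts on the two
columns separately, each time with determinant $\det G=1$. Thus $T_\Phi$ is a
Toeplitz operator whose symbol has determinant $\zeta^{-2}$. Its index is $2$,
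so $\dim W\ge2$.

The map $X\mapsto(GX)^*$ is an antilinear involution of $W$. Its fixed set is
\[
W_\R=\{X\in\cA^+\mid\Phi X\text{ is real}\},
\]
which therefore spans $W$. For $X\in W$ the function $\det X=\det(GX)$ contains
neither negative nor positive powers of $\lambda$, so it is constant.

Let $0\ne X\in W_\R$ and $F=\Phi X$. On $\Sone$ we have
\begin{equation}\label{eq:det}
\det X=|F_{11}|^2+\delta\,|F_{21}|^2 .
\end{equation}
If $\Delta>0$, then $\delta>0$ on some arc, so the constant \eqref{eq:det} is
nonnegative. If it were zero, then $F$ would vanish on that arc, and so would
$X$. This is impossible, because $X\neq0$ is holomorphic in the unit disk and
continuous up to the boundary. After scaling, $\det X=1$, and
$\Phi=FX^{-1}\in\cB$.

(3) For any value of $\Delta$, suppose that some $X\in W$ has $\det X\ne0$. For
$X'\in W$ we then have $X^{-1}X'=(GX)^{-1}GX'\in\cA^+\cap\cA^-$. Hence
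\begin{equation}\label{eq:W}
W=X\cdot(\cA^+\cap\cA^-).
\end{equation}
In particular, if $\Phi\in\cB$, then every nonzero element of $W_\R$ has
positive determinant.

Now let $t\in\C$, $\varrho=|t|^2$ and $a=1+\varrho\bar\mu^2\lambda^2/4$. Then
\begin{equation}\label{eq:sphere}
\arr10{t/\lambda}1
\arr{a}{\bar t\lambda}{-t\varrho\bar\mu^2\lambda/4}{a^*+\varrho\delta}
=\arr{a}{\bar t\lambda}{t/\lambda}{a^*}.
\end{equation}
The second factor lies in $\cA^+$, and the product is real. Its determinant is
\[
P(\varrho)=(1-\varrho|\mu|^2/4)^2+\Delta\varrho .
\]
If $\Delta\le0$ and $(\mu,\Delta)\ne(0,0)$, then $P$ has a positive zero. For
the corresponding $t$, the first factor is not in $\cB$.

(4) By \eqref{eq:det}, an element of $W_\R$ can have negative determinant only
if $\delta<0$ on all of $\Sone$, that is, if $\Delta<0$. In that case put
\[
J=(-\delta)^{-1/2}\arr0{\lambda^{-1}}\lambda0,\qquad J_0=J\sigma_3 .
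\]
The array $J$ is real with determinant $-1$, and conjugation by $\sigma_3$
preserves reality. From
$J_0^{-1}\Phi\,(X\sigma_3)=\sigma_3(J^{-1}\Phi X)\sigma_3$ we see that
$\Phi\in J_0\cB$ if and only if $W_\R$ contains an element of determinant $-1$.
So in all cases $\Phi\in\cB\cup J_0\cB$ if and only if $\det$ is not identically
zero on $W_\R$, or equivalently on $W$.

The operator
$K_\Phi X=(T_\Phi X,X_{11}(\lambda_0),X_{22}(\lambda_0))$ is Fredholm of index
zero. If $\det\not\equiv0$ on $W$, then $K_\Phi$ is injective by \eqref{eq:W}.
Conversely, if $K_\Phi$ is injective, then $X_{11}(\lambda_0)$ and
$X_{22}(\lambda_0)$ are linear coordinates on $W$, and $\det$ is their product.
Thus $\cB\cup J_0\cB$ is the set where $K_\Phi$ is invertible. As $K_\Phi$ is
real analytic in $\Phi$, this is locally the nonvanishing of the determinant of
a finite matrix with real analytic entries.
\end{proof}

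\section{Generalized Weierstrass type representation}\label{sc:DPW}
\subsection{}
The group $\Lambda^+$ acts on spinors. For $X\in\cA^+$ with entries
$a=a_0+O(\lambda^2)$, $b=b_1\lambda+O(\lambda^3)$, and likewise $c$ and $d$,
define the ordinary matrix
\[
\rho(X)=\begin{pmatrix}d_0&\mu c_1/2\\ \mu b_1/2&a_0\end{pmatrix}.
\]
By \eqref{eq:product}, $\rho$ is an algebra homomorphism, and
$\det\rho(X)=\det X(0)$.

\begin{Lemma}\label{lem:rho}
For $B\in\Lambda^+$ and $s\in\C^2$ we have
$B\cN(s)B^{-1}-\cN(\rho(B)s)\in\cA^+$.
\end{Lemma}
\begin{proof}
Multiply by $\lambda^2$ and compute in $\cA^+/\lambda^2\cA^+$. If $\mu\ne0$,
then $\rho$ identifies this algebra with the $2\times2$ matrices. It sends
$\lambda^2\cN(s)$ to $\mu\,s\cdot(s_2,-s_1)$, which depends
${\rm SL}_2\C$-equivariantly on $s$. If $\mu=0$, then $\lambda^2\cN(s)$ is
off-diagonal. Conjugation by $B$ multiplies its entries $b$ and $c$ by $a_0^2$
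and $d_0^2$, while $\rho(B)=\di(d_0,a_0)$.
\end{proof}

\subsection{}
Let $M$ be an open Riemann surface with universal cover $\widetilde M$. Fix a
nowhere vanishing holomorphic $1$-form on $M$ and denote it by $dz$.

\begin{Definition}
A \emph{potential} on $M$ is a form $\eta=(\cN(s)+\eta_+)\,dz$, where
$s:M\to\C^2\setminus\{0\}$ is holomorphic and $\eta_+$ is a holomorphic map into
the Lie algebra of $\Lambda^+$.
\end{Definition}

The construction follows the pattern of \cite{DPW}.

\textbf{Step I.} Solve $d\Phi=\Phi\eta$ for $\Phi:\widetilde M\to\Lambda$, with
any initial value.

\textbf{Step II.} On the open set $M_\Phi=\Phi^{-1}(\cB)$ write $\Phi=FB$ with
$F\in\LR$ and $B\in\Lambda^+_{>0}$.

\textbf{Step III.} Insert $F(z_0)^{-1}F$ into the Sym formula.

\begin{Theorem}\label{thm:DPW}
Let $\kappa,\tau,H$ be arbitrary real numbers.
\begin{enumerate}
\item On the universal cover of each component of $M_\Phi$, the map $F$ is an
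extended frame of a conformal immersion into $E(\kappa,\tau)$ of constant mean
curvature $H$. Its spinor is $\psi=\rho(B)s$.
\item If $4H^2+\kappa>0$, then $M_\Phi=\widetilde M$. In all cases, a path in
$M_\Phi$ that accumulates at a point of $\widetilde M\setminus M_\Phi$ has
infinite length in the induced metric.
\item Every conformal immersion $f:M\to E(\kappa,\tau)$ of constant mean
curvature $H$ is obtained, up to an isometry, from a potential on $M$ and a
solution $\Phi$ with $M_\Phi=\widetilde M$.
\end{enumerate}
\end{Theorem}
\begin{proof}
(1) The spinor $\psi=\rho(B)s$ is nowhere zero. We have
$F^{-1}dF=B\eta B^{-1}-dB\,B^{-1}$ and $\cN(\psi)^*\in\cA^+$. By
Lemma~\ref{lem:rho}, the form
\[
F^{-1}dF-\cN(\psi)dz-\cN(\psi)^*d\bar z
\]
takes values in $\cA^+$. It is also real and traceless, so it equals
$-\frac i2A\sigma_3$ for a real $1$-form $A$. Thus $F^{-1}dF$ is a flat
connection form of the shape \eqref{eq:alpha}, and Theorem~\ref{thm:flat}
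applies.

(2) The first claim is Theorem~\ref{thm:Iwasawa}(2). Let $z(t)$, $0\le t<1$, be
a path of finite length in $M_\Phi$, and let $z(t_n)\to z_*\in\widetilde M$ with
$t_n\to1$. Along the path, multiply $F$ on the right by a ${\rm U}_1$-valued
function so that $A(\dot z)=0$. Then $\|F^{-1}\dot F\|$ is bounded by a constant
times the speed $2|\psi|^2|\dot z|$. Hence $F$ converges in $\LR$ as $t\to1$.
Consequently $F^{-1}\Phi$ converges in $\Lambda^+$ along $t_n$, and
$z_*\in M_\Phi$.

(3) Circle bundles over $M$ are trivial, so $f$ lifts to $\mathcal P$. The sign
ambiguity of $\psi$ defines a class in $H^1(M,\mathbb Z/2)$. Since $\pi_1(M)$ is
free, this class is the reduction of the class of a map $M\to\Sone$. After
rotating the lift by that map, $\psi$ is single valued. Thus $\alpha^\lambda$ is
defined on $M$. Let $F$ be an extended frame on $\widetilde M$.

The coefficient $V=\alpha^\lambda(\partial_{\bar z})$ takes values in the Lie
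algebra of $\Lambda^+$. The equation $B_{\bar z}=-VB$ has solutions in $\cA^+$
close to $1$ on small disks, by the Cauchy transform and the contraction
principle. Their determinants are holomorphic in $z$. Dividing by square roots
of them, we get local solutions $B_j$ in $\Lambda^+$. The maps $B_j^{-1}B_k$
form a holomorphic $\Lambda^+$-valued cocycle which is topologically trivial. By
Bungart's theorem \cite{Bungart}, a topologically trivial holomorphic principal
bundle over a Stein manifold, whose structure group is a complex Banach Lie
group, is holomorphically trivial. So there is a global solution
$B:M\to\Lambda^+$.

Now $\Phi=FB$ is holomorphic, and
$\eta=\Phi^{-1}d\Phi=B^{-1}\alpha^\lambda B+B^{-1}dB$ is defined on $M$. By
Lemma~\ref{lem:rho}, $\eta$ equals $\cN(s)dz$ modulo $\cA^+$, where
$s=\rho(B)^{-1}\psi\ne0$. The functions $s_j^2$ are constant multiples of
Fourier coefficients of $\eta/dz$, so $s$ is holomorphic. Thus $\eta$ is a
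potential. Normalizing $B$ into $\Lambda^+_{>0}$ only changes the lift of $f$.
\end{proof}

\begin{Remark}
Locally one can take $\eta_+=0$, by the argument of Wu \cite{Wu}. The frame $F$
of Step II is real analytic, so we may treat $z$ and $\bar z$ as independent
variables near $z_0$. Rotate the lift so that $A'(z,\bar z_0)=0$. Then
$\Phi(z)=F(z,\bar z_0)$ has the \emph{normalized potential}
$\cN(\psi(z,\bar z_0))\,dz$, and $\Phi^{-1}F\in\Lambda^+$ because
$F_{\bar z}=FV$. So every CMC surface in $E(\kappa,\tau)$ is locally given by
two holomorphic functions without common zeros.
\end{Remark}

\begin{Example}
Take $s=(1,0)^t$ and $\eta_+=0$. Then $\Phi$ is the first factor in
\eqref{eq:sphere}, with $t=-2z$. Where $P(\varrho)>0$, the right-hand side
divided by $\sqrt{P(\varrho)}$ is an extended frame. We obtain a surface of
revolution with $x_1+ix_2=t/(1+\varrho\bar\mu^2/4)$. For $\R^3$ and $H=1$,
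formula \eqref{eq:Sym} gives $x_3=2\varrho/(4+\varrho)$, the unit sphere. For
$\Nil$ and $H=0$ it gives $x_3=0$, and the disk $\varrho<16$ covers the whole
horizontal plane.
\end{Example}

\section{Constant mean curvature tori}\label{sc:tori}
\begin{Theorem}\label{thm:tori}
Let $\kappa\le0$ and $\tau,H\in\R$. There is an immersed torus of constant mean
curvature $H$ in $E(\kappa,\tau)$ if and only if $4H^2+\kappa>0$.
\end{Theorem}
Necessity is well known. The vertical cylinders over concentric horocycles, or
over parallel lines if $\kappa=0$, foliate the space and have mean curvature
$\sqrt{-\kappa}/2$. A compact surface touches one of them from its mean convex
side, so $|H|>\sqrt{-\kappa}/2$ by the strong maximum principle.

For the converse we assume from now on that $\kappa\le0$, $H>0$ and $\Delta>0$.
Describing tori by abelian integrals on a spectral curve goes back to
\cite{Hitchin,Bob}, and solving the closing conditions by perturbation goes back
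to \cite{EKT,Jaggy}. We use a spectral curve whose branch points are close to
$0$ and $\infty$. The problem then reduces to one about an elliptic curve that
does not involve $\kappa$, $\tau$ or $H$.

\subsection{}
Put $\nu=H(\lambda)/\sqrt\Delta$, so that $\delta=\Delta(1-\nu^2)$. The set
$I=\{\lambda\in\Sone\mid\nu\ge1\}$ is a closed arc of length less than $\pi$,
possibly a point. It contains $1$, and $\zeta_1,\zeta_2$ are the squares of its
endpoints. Near $I$ we use $\zeta$ as a coordinate. The array
\[
\mathbf e=\arr{i\nu}{\lambda^2/\sqrt\Delta}{\lambda^{-2}/\sqrt\Delta}{-i\nu}
\]
is real and satisfies $\mathbf e^2=-1$. Its entries have the opposite parity to
those of $\cA$. Hence
\[
\exp(p\,\mathbf e)=\cos p+\mathbf e\sin p\in\LR
\]
for every real odd function $p$ that is holomorphic near $\Sone$.

For such $p$, Hermite interpolation gives a unique decomposition near $I$,
\[
\tau(\lambda)\,p=\delta q+\ell,\qquad
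\ell\in\operatorname{span}(\lambda,\lambda^{-1}),
\]
with $q$ holomorphic. Put $L(p)=q(1)$. This number is real by uniqueness, and
\eqref{eq:S} gives
\begin{equation}\label{eq:L}
\mathcal S\big((\bar\mu\zeta-\mu)p\big)=\tfrac i2\bar\mu^2L(p).
\end{equation}

\begin{Lemma}\label{lem:indep}
The real linear map $u\mapsto(p(1),L(p))$, where
$p=u\lambda^{-1}+\bar u\lambda$, is an isomorphism $\C\to\R^2$.
\end{Lemma}
\begin{proof}
We use the basis $H(\lambda),\tau(\lambda)$ of these functions $p$. Put
$k=\tau^2-\kappa/4\ge0$. From
\[
\tau(\lambda)^2=\delta+k,\qquad 1=\nu+\frac{\delta}{\Delta(1+\nu)}
\]
we obtain
\[
L(\tau(\cdot))=1+\frac{k}{\Delta(1+\nu(1))},\qquad
L(H(\cdot))=-\frac{\tau}{\sqrt\Delta\,(1+\nu(1))}.
\]
The determinant $H\,L(\tau(\cdot))-\tau L(H(\cdot))$ is therefore positive.
\end{proof}

Let $F\in\LR$ be holomorphic near $\Sone$. Since $\delta\le0$ on $I$, we have
$|F_{11}|^2=1+|\delta||F_{21}|^2$ there. So $\log(F_{11}/F_{22})$ has a
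holomorphic branch near the whole of $I$. Let $x(F)\in E(\kappa,\tau)$ be the
point given by \eqref{eq:Sym} with such a branch. By \eqref{eq:S} it does not
depend on the branch, and $x(FK)=x(F)$ for $K\in{\rm U}_1$.

\begin{Lemma}\label{lem:closing}
If $p(1)\in2\pi\mathbb Z$ and $L(p)=0$, then $x(\exp(p\,\mathbf e)F)=x(F)$.
\end{Lemma}
\begin{proof}
Put $Q=\exp(p\,\mathbf e)$. Then $Q=1$ at $\lambda=1$, so $x_1+ix_2$ is
unchanged. Further,
\[
(QF)_{11}=e^{ip}F_{11}\cdot\big(1+i(\nu-1)e^{-ip}\sin p\big)\cdot
\Big(1-\frac{\delta Q_{12}F_{21}}{Q_{11}F_{11}}\Big).
\]
On $I$ the first bracket has real part $1+(\nu-1)\sin^2p>0$. The second bracket
also has positive real part there, because $|\delta||Q_{12}|^2<|Q_{11}|^2$ and
$|\delta||F_{21}|^2<|F_{11}|^2$. So the principal logarithms of both brackets
are holomorphic near $I$. They are divisible by $\delta\sin p$, and hence by
$(\zeta-1)\zeta\delta$. The same holds for $(QF)_{22}=((QF)_{11})^*$.

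Thus $\log(F_{11}/F_{22})$ changes by $2ip$, up to a constant and a multiple of
$(\zeta-1)\zeta\delta$. By \eqref{eq:S} and \eqref{eq:L}, the coordinate $x_3$
changes by $-L(p)=0$.
\end{proof}

\subsection{}
For $\beta=(\beta_1,\beta_2)$ with distinct nonzero entries, consider the
elliptic curve
\[
\Sigma:\quad y^2=\zeta(\zeta-\beta_1)(\zeta-\beta_2),
\]
with a homology basis $\gamma_1,\gamma_2$ varying continuously with $\beta$. Let
$O$ be the point over $\zeta=0$. Over $|\zeta|>\max|\beta_j|$ we use $\lambda$
as a coordinate on $\Sigma$, by
\[
y=\lambda^3r,\qquad r=\big((1-\beta_1/\zeta)(1-\beta_2/\zeta)\big)^{1/2},\qquad
r(\infty)=1 .
\]
If $|\beta_j|<1$, let $\Sigma_0$ be the part of $\Sigma$ over $|\zeta|\le1$. Its
boundary is the circle $|\lambda|=1$.

\begin{Lemma}\label{lem:spectral}
There is $\beta$ with $|\beta_j|<1$, and there are multivalued meromorphic
functions $p_1,p_2$ on $\Sigma_0$, with the following properties.
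\begin{enumerate}
\item $p_j$ is holomorphic except for at most a simple pole at $O$, and
$\oint_{\gamma_k}dp_j=2\pi\delta_{jk}$.
\item On the boundary, a branch of $p_j$ is a real odd function of $\lambda$,
holomorphic near $\Sone$.
\item This branch satisfies $p_j(1)\in2\pi\mathbb Q$ and $L(p_j)=0$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The form $\varpi=d\zeta/y$ is holomorphic, and $\varpi'=d\zeta/(\zeta y)$ has
only a double pole at $O$. They form a basis of $H^1(\Sigma,\C)$, since no
function on $\Sigma$ has a single simple pole. Let $dp_j^0$ be their linear
combination with periods $2\pi\delta_{jk}$, and normalize $p_j^0(\infty)=0$.
Near $\infty$ the function $p_j^0$ is odd, and
\[
p_j^0=u_j\lambda^{-1}+O(\lambda^{-3}).
\]
The vector $u=(u_1,u_2)$ is locally holomorphic in $\beta$. It is nonzero,
because $\varpi$ is a combination of the $dp_j^0$ and does not vanish at
$\infty$. Rescaling the curve gives, for $t\in\C^\times$,
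\begin{equation}\label{eq:scale}
p_j^0(\lambda;t^2\beta)=p_j^0(\lambda/t;\beta),\qquad u(t^2\beta)=t\,u(\beta).
\end{equation}
Put $\Pi_k=\oint_{\gamma_k}\varpi'$, so that $(\Pi_1,\Pi_2)\ne0$. Then
$\Pi_1dp_1^0+\Pi_2dp_2^0=2\pi\varpi'$. Since $\varpi'$ vanishes at $\infty$, we
get $\Pi_1u_1+\Pi_2u_2=0$.

Take $\beta=(e^{i\vartheta},e^{-i\vartheta})$ with $0<\vartheta<\pi$, and let
$\gamma_1$ encircle the arc $\{\zeta=e^{it}:|t|\le\vartheta\}$. Then
\[
\Pi_1=\pm4i\int_0^\vartheta\frac{\cos t\,dt}{\sqrt{2\cos t-2\cos\vartheta}} .
\]
The integral is positive for $\vartheta\le\pi/2$ and tends to $-\infty$ as
$\vartheta\to\pi$. So it vanishes for some $\vartheta$. Near that point,
$u_2/u_1=-\Pi_1/\Pi_2$ is a nonconstant holomorphic function of
$\beta_1/\beta_2$ with a zero. Hence there is a point $\beta^0$ at which
$u_2/u_1$ is real and has nonzero derivative. By \eqref{eq:scale}, the map
$\beta\mapsto u$ is biholomorphic near $\beta^0$. Multiplying $\beta^0$ by a
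complex number of modulus one, we can also arrange that
\begin{equation}\label{eq:beta0}
L(u_j\lambda^{-1}+\bar u_j\lambda)=0\quad\text{at }\beta^0,\qquad j=1,2 .
\end{equation}
Indeed, $u_1$ and $u_2$ lie on one real line, and we rotate it into the kernel.

Now let $\beta=\varepsilon^2\beta'$, where $\beta'$ ranges over a small closed
ball around $\beta^0$ and $\varepsilon>0$ is small. We work with the norm
$\|\sum c_n\lambda^n\|=\sum2^{|n|}|c_n|$, in which $L$ and evaluation at $1$ are
continuous. Uniformly in $\beta'$,
\[
r=1+O(\varepsilon^2),\qquad
p_j^0=\varepsilon u_j(\beta')\lambda^{-1}+O(\varepsilon^3).
\]
Put $p_j=p_j^0+rh_j$, where $h_j$ is an odd power series in $\lambda$. Since
$rh_j=(y/\zeta)(h_j/\lambda)$, the function $p_j$ has property (1). With
$P_-=1-P_+$, it is real on $\Sone$ if and only if
\[
P_+(rh_j)-\big(P_-(rh_j)\big)^*=(p_j^0)^* .
\]
The real linear operator on the left is the identity up to $O(\varepsilon^2)$.
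So there is a unique solution, continuous in $\beta'$, and
\[
p_j=\varepsilon\big(u_j(\beta')\lambda^{-1}+\overline{u_j(\beta')}\lambda\big)
+O(\varepsilon^3).
\]
This gives (2). The continuous maps
\[
\Psi_\varepsilon(\beta')=\varepsilon^{-1}
\big(p_1(1),\,p_2(1),\,L(p_1),\,L(p_2)\big)\in\R^4
\]
converge uniformly as $\varepsilon\to0$. By Lemma~\ref{lem:indep}, the limit
$\Psi_0$ is a diffeomorphism onto its image, and by \eqref{eq:beta0} we have
$\Psi_0(\beta^0)\in\R^2\times\{0\}$. By the homotopy invariance of the Brouwer
degree, for small $\varepsilon$ the image of $\Psi_\varepsilon$ contains a
neighborhood of $\Psi_0(\beta^0)$. It therefore contains a point of
$(2\pi\varepsilon^{-1}\mathbb Q)^2\times\{0\}$, which gives (3).
\end{proof}

\subsection{}
Fix data as in Lemma~\ref{lem:spectral}, and put $Y=y/\zeta$. This function has
a simple pole at $O$ and equals $\lambda r$ near $\Sone$.

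\begin{Lemma}\label{lem:potential}
There is $C\in\Lambda$, holomorphic near $\Sone$, such that $\xi\,dz$ with
$\xi=C^{-1}(Y\mathbf e)C$ is a potential on $\C$.
\end{Lemma}
\begin{proof}
Take
\[
C=\arr{r^{-1/2}}00{r^{1/2}}\arr1m01
\]
with $m$ odd. Then $\xi$ is traceless, $\det\xi=Y^2$, and
\[
\xi_{21}=\frac1{\lambda\sqrt\Delta},\qquad
\xi_{11}=i\nu Y+\frac{\delta m}{\lambda\sqrt\Delta}.
\]
Choose $m$ so that $\xi_{11}$ is the polynomial of degree at most one in $\zeta$
that interpolates the even function $i\nu Y$ at $\zeta_1,\zeta_2$. Then $m$ is
odd and holomorphic near $\Sone$. The equation $\det\xi=Y^2$ gives
\[
\frac{\xi_{12}}{\lambda\sqrt\Delta}
=\frac{(\zeta-\beta_1)(\zeta-\beta_2)+\zeta\,\xi_{11}^2}{\zeta\delta}.
\]
The only possible finite poles of the right-hand side are $\zeta_1$ and
$\zeta_2$. They lie on $\Sone$, where the left-hand side is holomorphic. So this
function is a polynomial. Hence $\xi\in\cN(s)+\cA^+$, with $s=(s_1,0)^t$ and
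$-2s_1^2=1/\sqrt\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tori}]
Let $\Phi=C\exp(z\xi)$. By Theorem~\ref{thm:DPW}, $\Phi=FB$ on all of $\C$, and
$F$ is an extended frame of a conformal immersion of constant mean curvature
$H$. The reality of $F$ gives $B^{-1}=\Phi^{-1}\Phi^*(B^{-1})^*$. The left-hand
side is holomorphic inside $\Sone$ and the right-hand side just outside, so $B$
and $F$ are holomorphic near $\Sone$. By Theorem~\ref{thm:Sym}, we may take the
immersion to be $f(z)=x(F(z))$.

Choose $z_j\in\C$ such that $g_j=z_jY-p_j$ has no pole at $O$. The periods of
$g_j$ lie in $2\pi\mathbb Z$, so $\cos g_j$ and $\sin g_j$ are single valued and
holomorphic on $\Sigma_0$. They are respectively even and odd under
$y\mapsto-y$, because this is true near the boundary. Hence $\cos g_j$ and
$(\sin g_j)/y$ are holomorphic functions of $\zeta$ on the closed unit disk.
Since $(\xi/Y)^2=-1$ and $\zeta\xi\in\cA^+$, we get
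\[
B_j:=\exp(g_j\,\xi/Y)=\cos g_j+\frac{\sin g_j}{y}\,\zeta\xi\in\Lambda^+ .
\]
Now $\exp(z_j\xi)=\exp(p_j\xi/Y)B_j$ and $C(\xi/Y)C^{-1}=\mathbf e$, so
\[
\Phi(z+z_j)=\exp(p_j\mathbf e)\,\Phi(z)\,B_j .
\]
The uniqueness of the Iwasawa decomposition yields
\[
F(z+nz_j)\in\exp(np_j\mathbf e)\,F(z)\,{\rm U}_1\qquad(n\in\mathbb Z).
\]
Take $n\geq1$ with $np_1(1),np_2(1)\in2\pi\mathbb Z$. Then
Lemma~\ref{lem:closing} gives $f(z+nz_j)=f(z)$ for $j=1,2$.

Finally, suppose that $t_1z_1+t_2z_2=0$ with real $t_j$. Then
$p=t_1p_1+t_2p_2$ has no pole and has real periods. So $\Im p$ is a single
valued harmonic function on $\Sigma_0$ that vanishes on the boundary. Thus $p$
is constant, and its periods $2\pi t_1$ and $2\pi t_2$ are zero. Therefore $z_1$
and $z_2$ are linearly independent over $\R$, and $f$ descends to an immersion
of the torus $\C/(nz_1\mathbb Z+nz_2\mathbb Z)$.
\end{proof}

\end{document}
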